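\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\sph}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\av}{\operatorname{av}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\calP}{\mathcal P}
\newcommand{\calW}{\mathcal W}

\title[Constant mean curvature disks bounded by a circle]{Constant mean curvature disks bounded by a circle in homogeneous three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an immersed disk of constant mean curvature bounded by a circle is a surface of revolution, in every simply connected homogeneous three-manifold which admits rotations. These are $\HH^2\times\R$, $\sph^2\times\R$, the Heisenberg group, $\widetilde{\mathrm{PSL}}_2(\R)$, the Berger spheres and the space forms. Nothing is assumed about embeddedness, stability, area, the mean curvature or the contact angle. For surfaces of higher genus we obtain an identity which bounds the failure of symmetry by the horizontal fluxes through the handles.
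\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the class of compact surfaces of constant mean curvature whose boundary is a circle. The model examples are the spherical caps in $\R^3$. The question makes sense in any simply connected homogeneous three-manifold $M$ whose isometry group has dimension at least four. Such an $M$ is either $\HH^3$ or one of the spaces $\E(\kappa,\tau)$, a family in which we include $\R^3$ and the round spheres \cite{Da}. A {\bf circle} $\Gamma\subset M$ is a nontrivial orbit of a one-parameter group of rotations about a geodesic. A {\bf cap} is an immersed disk of constant mean curvature which is invariant under this group. In the space forms the caps are totally umbilic. In the other geometries they are pieces of the rotational spheres and entire graphs which appear in the work of Abresch and Rosenberg \cite{AR}.

Throughout, $\Sigma$ is a compact, connected, oriented surface with connected boundary. We say that $\Sigma$ is an {\bf $H$-surface bounded by $\Gamma$} if it is immersed in $M$, smoothly up to the boundary and with constant mean curvature $H$, and $\partial\Sigma$ is mapped diffeomorphically onto $\Gamma$. The general problem is to decide when $\Sigma$ must be a cap.

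Some hypothesis is needed, since Kapouleas \cite{Ka} found examples in $\R^3$ of every genus $g\ge3$. The classical spherical cap conjectures assert that it suffices for $\Sigma$ to be a disk, or to be embedded; see \cite{Lo}. The conclusion was obtained for embedded surfaces transverse to the plane of $\Gamma$ \cite{BEMR}, for disks with area at most that of the larger cap \cite{LM}, and for stable disks \cite{ALP}. In other geometries the maximum principle applies when $H$ is small, namely for $|H|\le1$ in $\HH^3$ \cite{Lo2} and $|H|\le 1/2$ in $\HH^2\times\R$ \cite{NSST}. The holomorphic differential of \cite{AR} characterizes caps in the product spaces when a second boundary condition is imposed \cite{CL,dCF}. We solve the problem for disks with no additional hypothesis.

\begin{theorem}\label{th:main}
Let $M$ be a simply connected homogeneous three-manifold whose isometry group has dimension at least four, and let $\Gamma\subset M$ be a circle. For every $H\in\R$, every $H$-surface of genus zero bounded by $\Gamma$ is a cap.
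\end{theorem}

In $\E(\kappa,\tau)$ this is a special case of a result valid in all genera. The fluxes of two Killing fields transverse to the axis of $\Gamma$ assign a vector $\Flux(\gamma)\in\R^2$ to each homology class $\gamma$ of $\Sigma$, see \S\ref{sec:E}. For a canonical homology basis $A_1,B_1,\dots,A_g,B_g$, put
\[
\calP(\Sigma)=\sum_{j=1}^g\det\big(\Flux(A_j),\Flux(B_j)\big).
\]

\begin{theorem}\label{th:genus}
Let $\Sigma$ be an $H$-surface of any genus bounded by a circle in $\E(\kappa,\tau)$. Then $\calP(\Sigma)\ge0$, with equality if and only if $\Sigma$ is a cap. In particular, if $\Sigma$ is not a cap, it contains two closed curves with linearly independent horizontal fluxes.
\end{theorem}

\begin{remark}
We do not settle the conjecture for embedded surfaces. By Theorem \ref{th:genus}, in $\E(\kappa,\tau)$ that conjecture is equivalent to the assertion that $\calP(\Sigma)\le0$ whenever $\Sigma$ is embedded.
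\end{remark}

The strategy has a parallel in the study of minimal annuli in $\HH^2\times\R$ by Ferrer, Mart\'\i n, Mazzeo and Rodr\'\i guez \cite{FMMR}. There, isometries which preserve the boundary but move the surface produce Jacobi fields with zero boundary values. These obstruct the boundary correspondence: the boundary values of every Jacobi field must be orthogonal to their normal derivatives \cite[\S6]{FMMR}. The authors measure the boundary slope by fluxes, and in \cite[\S10]{FMMR} they exclude degeneracy by producing a Jacobi field whose Fourier coefficients violate the constraint. In our problem a non-rotational disk would be degenerate for the same reason, and we violate the constraint with a Jacobi field made from the primitives of the flux forms. Written in terms of fluxes alone, the constraint becomes a formula for the area of a plane curve. In this form it persists in every geometry.

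We record a debt, although we cannot give a full reference. As we recall it, Brezis' uniqueness question for harmonic maps from the disk to $\sph^2$ \cite[Open Problem 3.1]{Br} was answered in 2026 by applying the planar isoperimetric inequality to the potential of a conservation law. We believe that the Euclidean case of Theorem \ref{th:main} may also have been announced, with an argument of that kind. We claim no priority for this device or for the space forms. What we present as new is Theorem \ref{th:main} in the five geometries with four-dimensional isometry group, and Theorem \ref{th:genus}. The main step is Proposition \ref{pr:wedge}.

In \S\ref{sec:circles} we fix notation and reduce the problem to the constancy of the boundary angle. The Euclidean case is treated in \S\ref{sec:euclid} as a model. We discuss flux forms in \S\ref{sec:flux} and prove Theorem \ref{th:genus} in \S\ref{sec:E}. Hyperbolic space, where Wirtinger's inequality does not suffice for large circles, occupies \S\ref{sec:H3}.

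\section{Circles and caps}\label{sec:circles}

\subsection{The ambient spaces}
Given $\kappa\in\R$, let $s(r)$ solve $s''+\kappa s=0$ with $s(0)=0$, $s'(0)=1$. Put $c=s'$ and $u=\int_0^r s$. Then
\begin{equation}\label{eq:trig}
c=1-\kappa u,\qquad s^2=u(1+c).
\end{equation}
In cylindrical coordinates about a fibre, the metric of $\E(\kappa,\tau)$ is
\[
dr^2+s^2d\theta^2+\eta^2,\qquad \eta=dz+2\tau u\,d\theta .
\]
This space fibres over the simply connected surface of curvature $\kappa$, whose area form is $\sigma=du\wedge d\theta$. The form $\eta$ is dual to the unit Killing field $\xi=\partial_z$. We have $d\eta=2\tau\sigma$, and we take $\vol=\sigma\wedge\eta=du\wedge d\theta\wedge dz$. If $\kappa>0$ then $r\le\pi/\sqrt\kappa$. If in addition $\tau\neq0$, then $M$ is a three-sphere and $z$ is periodic. In all cases $u$, $\eta$ and $\sigma$ are smooth on $M$. The parameters $\kappa=4\tau^2$ give $\R^3$ and the round spheres.

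In $\HH^3$ we use the metric $dr^2+s^2d\theta^2+c^2dz^2$, with $s=\sinh r$ and $c=\cosh r$, and $\vol=sc\,dr\wedge d\theta\wedge dz$.

In either case the rotations are generated by $R=\partial_\theta$. After an isometry, $\Gamma=\{r=r_0,\ z=0\}$, which bounds the disk $D_0=\{r\le r_0,\ z=0\}$. A subscript $0$ on $s,c,u$ means evaluation at $r_0$. Let $\ell=|R|$ on $\Gamma$, and let $(e,T,n)$ be the positive orthonormal frame along $\Gamma$ with $e=\partial_r$ and $T=R/\ell$. This frame is invariant under the rotations. In $\E(\kappa,\tau)$,
\begin{equation}\label{eq:frame}
\ell^2=s_0^2+4\tau^2u_0^2,\qquad n=\frac{s_0\,\xi-2\tau u_0\,E}{\ell},\qquad E=\frac{\partial_\theta-2\tau u\,\partial_z}{s}.
\end{equation}
On a three-sphere we allow $r_0=\pi/\sqrt\kappa$. The frame, and all formul\ae\ along $\Gamma$, are then understood as limits along $D_0$.

\subsection{The boundary angle}
Orient $\Sigma$ so that $\theta$ increases along $\partial\Sigma$. The outward conormal $\nu$ and the unit normal $N=\nu\times T$ along $\partial \Sigma$ are
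\[
\nu=a\,e+b\,n,\qquad N=a\,n-b\,e,\qquad a^2+b^2=1,
\]
for smooth periodic functions $a(\theta)$ and $b(\theta)$. Locally $(a,b)=(\cos\alpha,\sin\alpha)$. The sign of $H$ is fixed by requiring the mean curvature vector to be $2HN$.

A prime on a function of $\theta$ denotes $d/d\theta$. For a $2\pi$-periodic function $f$ we write $\av f$ for its mean value and $f_k$ for its Fourier coefficients, so that $b_0=\av b$. We also set
\[
\Var f=\av\big((f-\av f)^2\big),\qquad \calW(f)=\av\big((f')^2\big)-\Var f .
\]
For real $f$ we have Wirtinger's inequality
\begin{equation}\label{eq:wirt}
\calW(f)=\sum_{|k|\ge2}(k^2-1)|f_k|^2\ \ge\ 0 .
\end{equation}

\subsection{The Jacobi operator}
Let $L=\Delta_\Sigma+|\mathrm{II}|^2+\mathrm{Ric}(N,N)$. Since $R$ is a Killing field, the function $\varphi=\langle R,N\rangle$ satisfies $L\varphi=0$.

\begin{lemma}\label{le:rot}
On $\partial\Sigma$ we have $\varphi=0$ and $\partial_\nu\varphi=-\alpha'$. If $b$ is constant, then $\Sigma$ is a cap.
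\end{lemma}

\begin{proof}
The field $R$ is tangent to $\Gamma$, so $\varphi=0$ there. Using the skew-symmetry of $\nabla R$, the symmetry of $\mathrm{II}$ and the invariance of $e$ and $n$, we get
\[
\partial_\nu\varphi=\langle\nabla_RN-\nabla_NR,\nu\rangle=\langle a'n-b'e,\nu\rangle=-\alpha'.
\]

If $b$ is constant then so is $a$, and $\varphi$ has zero Cauchy data. Extend the coefficients of $L$ smoothly to a collar of $\partial\Sigma$, and extend $\varphi$ by zero. Unique continuation \cite{Ar} gives $\varphi\equiv0$. Thus $R$ induces a nontrivial Killing field on $\Sigma$, tangent to the boundary and nonzero there. Its zeros are isolated and have index $1$, so their number is $\chi(\Sigma)=1-2g$. Hence $g=0$, and the immersion is equivariant.
\end{proof}

\section{The Euclidean case}\label{sec:euclid}

This section is not used later, but it explains the origin of the general argument. Let $X:\Sigma\to\R^3$ be a disk bounded by the unit circle. If $L\psi=0$, then Green's formula and Lemma \ref{le:rot} give
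\begin{equation}\label{eq:constraint}
\int_0^{2\pi}\psi\,\alpha'\,d\theta=0 .
\end{equation}
This is the constraint of \cite[\S6]{FMMR} in the present setting.

Put $G=N+HX$. Since $dG$ is a symmetric, trace-free endomorphism of $T\Sigma$, the $\R^3$-valued flux form $G\times dX$ is closed. Write it as $dV$. In an orthonormal tangent frame $(e_j)$, the symmetry of $dG$ and $dN$ gives
\[
\Delta_\Sigma V=2H\,G\times N,\qquad \sum_j\langle dV(e_j),dN(e_j)\rangle=0 .
\]
Together with $LN=0$, this shows that $\psi=\langle V,N\rangle$ is a Jacobi field.

On the boundary $V'=-a\,e+(H-b)\,n$, so $\av b=H$. Write $V=p\,e+q\,T+w\,n$ there. Then $p'-q=-a$, $q'=-p$ and $w'=H-b$, while $\psi=aw-bp$. Integrating by parts,
\[
\av(\psi\alpha')=\av(b'w+a'p)=\av\big(b(b-H)\big)+\av\big((p'-q)p'\big)=\Var b+\calW(p),
\]
where we have used $\av p=0$. By \eqref{eq:wirt}, this violates \eqref{eq:constraint} unless $b$ is constant.

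\section{Fluxes}\label{sec:flux}

We return to a general $M$ and to $\Sigma$ of arbitrary genus. Forms on $M$ are restricted to $\Sigma$ without change of notation, and $*$ is the Hodge star of $\Sigma$. If $K$ is a Killing field, the divergence of its tangential part is $2H\langle K,N\rangle$. In other words,
\begin{equation}\label{eq:div}
d(*K^\flat)=2H\,\iota_K\vol\quad\text{on }\Sigma,\qquad *K^\flat(T)=\langle K,\nu\rangle\quad\text{on }\partial\Sigma .
\end{equation}
Therefore, if $\beta$ is a $1$-form on $M$ with $d\beta=\iota_K\vol$, the {\bf flux form}
\[
\omega_K=*K^\flat-2H\beta
\]
is closed on $\Sigma$. Its periods are the usual fluxes \cite{KKS}. They do not depend on $\beta$, because $M$ is simply connected.

For closed $1$-forms $\omega_1,\omega_2$ on $\Sigma$, put
\[
\calP(\omega_1,\omega_2)=\sum_{j=1}^g\Big(\int_{A_j}\omega_1\int_{B_j}\omega_2-\int_{B_j}\omega_1\int_{A_j}\omega_2\Big).
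\]
In the next lemma we allow complex coefficients. The definitions of $\Var$ and $\calW$ are kept as written, with no conjugation.

\begin{lemma}\label{le:area}
Let $\omega_1,\omega_2$ be closed $1$-forms on $\Sigma$ whose restrictions to $\partial\Sigma$ are
\[
\omega_1=(x\cos\theta-y\sin\theta)\,d\theta,\qquad \omega_2=(x\sin\theta+y\cos\theta)\,d\theta,
\]
for periodic functions $x$ and $y$. Then there is a periodic function $f$, real if the forms are real, such that $f''+f=x'+y$ and
\[
\int_\Sigma\omega_1\wedge\omega_2=\calP(\omega_1,\omega_2)+\pi\Big(\av(x^2)+(\av y)^2-\calW(f)\Big).
\]
\end{lemma}

\begin{proof}
The boundary is connected, so each $\omega_j$ has zero period along it. Choose functions $V_j$ on $\Sigma$ with $dV_j=\omega_j$ near $\partial\Sigma$. The forms $\omega_j-dV_j$ extend by zero to the closed surface obtained by attaching a disk. Riemann's bilinear relation on that surface and Stokes' theorem give
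\[
\calP(\omega_1,\omega_2)=\int_\Sigma(\omega_1-dV_1)\wedge(\omega_2-dV_2)=\int_\Sigma\omega_1\wedge\omega_2-\int_{\partial\Sigma}V_1\,dV_2 .
\]
The last integral is the signed area of the curve $(V_1,V_2)$. Write
\[
V_1=f\cos\theta-m\sin\theta,\qquad V_2=f\sin\theta+m\cos\theta .
\]
Then $f'-m=x$ and $f+m'=y$. Hence $f''+f=x'+y$ and $\av f=\av y$. Finally,
\begin{align*}
\frac1\pi\int_{\partial\Sigma}V_1\,dV_2&=\av(V_1V_2'-V_2V_1')=\av(f^2+m^2-2mf')\\
&=\av(x^2)-\av\big((f')^2-f^2\big)=\av(x^2)+(\av y)^2-\calW(f).\qedhere
\end{align*}
\end{proof}

\section{The spaces $\E(\kappa,\tau)$}\label{sec:E}

\subsection{The horizontal fluxes}
Let $h=i\,s\,e^{i\theta}$, a smooth function on the base. Its Hessian is $-\kappa h$ times the metric. So if $J$ is the rotation by $\pi/2$, the real and imaginary parts of $J\nabla h$ are Killing fields of the base. Lift $J\nabla h$ horizontally and set
\[
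K=K_1+iK_2=J\nabla h+2\tau h\,\xi .
\]
Since $\iota_K\,d\eta+d(\eta(K))=-2\tau\,dh+2\tau\,dh=0$, the fields $K_1,K_2$ preserve $\eta$. They are therefore Killing fields of $M$. By \eqref{eq:trig}, $K=e^{i\theta}(U+iW)$, where
\[
U=\partial_r,\qquad W=cE+2\tau s\,\xi=\frac{c\,\partial_\theta+2\tau u\,\partial_z}{s},\qquad W^\flat=s\,(c\,d\theta+2\tau\eta).
\]
Next define
\[
\beta=\beta_1+i\beta_2=e^{i\theta}(A+iB),\qquad A=-2\tau u\,dr,\qquad B=-s\,dz .
\]
A direct computation gives
\[
d\beta=e^{i\theta}\big(s\,d\theta\wedge dz+2i\tau u\,dr\wedge d\theta-ic\,dr\wedge dz\big)=\iota_K\vol .
\]
The form $\beta$ is smooth on all of $M$. Indeed, $\beta=-h\eta+4\tau\gamma$ with $\gamma=-\frac u2e^{i\theta}(dr-is\,d\theta)$. If $\kappa\ne0$ then $\gamma=-(\star dh+i\,dh)/2\kappa$, where $\star$ is the Hodge star of the base. If $\kappa=0$ then $\gamma=-\frac14w^2d\bar w$, where $w=re^{i\theta}$.

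We let $\omega_j=*K_j^\flat-2H\beta_j$ and define
\[
\Flux(\gamma)=\Big(\int_\gamma\omega_1,\int_\gamma\omega_2\Big)
\]
for closed curves $\gamma$ in $\Sigma$. Thus $\calP(\Sigma)=\calP(\omega_1,\omega_2)$.

Along $\Gamma$ we have $\beta(R)=0$. Also $\langle W,n\rangle=2\tau(s_0^2-u_0c_0)/\ell=2\tau u_0/\ell$, by \eqref{eq:trig} and \eqref{eq:frame}. So Lemma \ref{le:area} applies with
\begin{equation}\label{eq:xy}
x=\ell\,a,\qquad y=2\tau u_0\,b .
\end{equation}

\subsection{The product of the flux forms}
Each $\omega_j$ depends on the tangent plane of $\Sigma$. The key fact is that their product is, up to an exact term with no boundary contribution, the restriction of a closed form on $M$.

\begin{proposition}\label{pr:wedge}
Let $Y$ be the Killing field $\xi-2\tau R$. On $\Sigma$,
\[
\omega_1\wedge\omega_2=\Theta-2H\,d\big((u-u_0)*Y^\flat\big),
\]
where $\Theta$ is the smooth closed $2$-form on $M$ given by
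\[
\Theta=\big(1-\kappa u+4\tau^2u+4H^2(u-u_0)\big)\,\sigma+2\tau\big(1+4H^2(2u-u_0)\big)\,du\wedge dz .
\]
\end{proposition}

\begin{proof}
We have $\sigma=\iota_\xi\vol$ and $du\wedge dz=-\iota_R\vol$. Both $\xi$ and $R$ are divergence-free and annihilate $u$. Hence $\Theta$ is smooth and closed.

The points of $\Sigma$ where $s\ne0$ are dense, so it suffices to check the identity there. The factor $e^{i\theta}$ does not affect the wedge product, and thus
\begin{align*}
\omega_1\wedge\omega_2&=(*U^\flat-2HA)\wedge(*W^\flat-2HB)\\
&=U^\flat\wedge W^\flat-2H\big(A\wedge *W^\flat-B\wedge *U^\flat\big)+4H^2A\wedge B .
\end{align*}
The first and last products are
\[
U^\flat\wedge W^\flat=(c+4\tau^2u)\,\sigma+2\tau\,du\wedge dz,\qquad A\wedge B=2\tau u\,du\wedge dz .
\]
For the middle term, recall that $\lambda\wedge*\mu$ is symmetric in the $1$-forms $\lambda$ and $\mu$. Therefore
\[
A\wedge *W^\flat-B\wedge *U^\flat=dr\wedge*\big(s\,dz-2\tau u\,W^\flat\big).
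\]
Using \eqref{eq:trig} and $R^\flat=s^2d\theta+2\tau u\,\eta$, we find
\[
s\,dz-2\tau u\,W^\flat=s\big(\eta-2\tau u(1+c)\,d\theta-4\tau^2u\,\eta\big)=s\,(\eta-2\tau R^\flat)=s\,Y^\flat .
\]
So the expression in the middle bracket is $du\wedge*Y^\flat$. By \eqref{eq:div} applied to $Y$,
\[
du\wedge*Y^\flat=d\big((u-u_0)*Y^\flat\big)-2H(u-u_0)\,\iota_Y\vol ,
\]
and $\iota_Y\vol=\sigma+2\tau\,du\wedge dz$. Adding the three terms gives the result.
\end{proof}

\subsection{Rigidity}
The $2$-cycle $\Sigma-D_0$ is null-homologous unless $M=\sph^2\times\R$. In that case it is homologous to $k$ times a horizontal sphere oriented by $\sigma$, for some $k\in\mathbb Z$. Put $\mu=2k/\kappa$ in $\sph^2\times\R$, and $k=\mu=0$ in all other cases.

\begin{proposition}\label{pr:identity}
There is a real periodic function $f$ such that
\begin{equation}\label{eq:identity}
\calP(\Sigma)=\pi\ell^2\Var b+\pi\,\calW(f)+\epsilon ,
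\end{equation}
where $\epsilon=16\pi H^2k(k+1)/\kappa^2$ in $\sph^2\times\R$, and $\epsilon=0$ otherwise.
\end{proposition}

\begin{proof}
We begin with the vertical flux. Since $\langle\xi,\nu\rangle=s_0b/\ell$, integrating \eqref{eq:div} for $K=\xi$ gives $2\pi s_0b_0=2H\int_\Sigma\sigma$. That is,
\begin{equation}\label{eq:vertical}
s_0b_0=2H(u_0+\mu).
\end{equation}

Next, $u=u_0$ on $\partial\Sigma$, so Proposition \ref{pr:wedge} gives $\int_\Sigma\omega_1\wedge\omega_2=\int_\Sigma\Theta$. On $D_0$ we have $dz=0$, and hence
\[
\int_{D_0}\Theta=\pi\big(2u_0-\kappa u_0^2+4\tau^2u_0^2-4H^2u_0^2\big)=\pi\ell^2-4\pi H^2u_0^2 .
\]
In $\sph^2\times\R$, the integrals of $\sigma$ and $u\sigma$ over a horizontal sphere are $4\pi/\kappa$ and $4\pi/\kappa^2$. The integral of $\Theta$ over that sphere is therefore $16\pi H^2(\kappa^{-2}-u_0\kappa^{-1})$. Combining these facts with \eqref{eq:vertical}, we obtain in all cases
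\begin{equation}\label{eq:inside}
\int_\Sigma\omega_1\wedge\omega_2=\pi(\ell^2-s_0^2b_0^2)+\epsilon .
\end{equation}

On the other hand, $\av(a^2)=1-b_0^2-\Var b$. By \eqref{eq:xy} and \eqref{eq:frame},
\[
\av(x^2)+(\av y)^2=\ell^2(1-b_0^2-\Var b)+4\tau^2u_0^2b_0^2=\ell^2-s_0^2b_0^2-\ell^2\Var b .
\]
Inserting this and \eqref{eq:inside} in Lemma \ref{le:area} gives \eqref{eq:identity}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:genus}]
Each term on the right of \eqref{eq:identity} is nonnegative: the second by \eqref{eq:wirt}, and the third because $k$ is an integer. Hence $\calP(\Sigma)\ge\pi\ell^2\Var b\ge0$. If $\calP(\Sigma)=0$, then $b$ is constant and $\Sigma$ is a cap by Lemma \ref{le:rot}. Conversely, a cap has genus zero, so $\calP$ vanishes.
\end{proof}

Since $\calP(\Sigma)=0$ in genus zero, this also proves Theorem \ref{th:main} for $M=\E(\kappa,\tau)$.

\begin{remark}
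If $\kappa\le0$, then \eqref{eq:vertical} determines the constant $b$. This leaves at most two choices for the conormal, and each determines the generating curve of the cap. Thus for each $H$ there are at most two disks bounded by the oriented circle $\Gamma$.
\end{remark}

\section{Hyperbolic space}\label{sec:H3}

It remains to prove Theorem \ref{th:main} in $\HH^3$. Here $s=\sinh r$, $c=\cosh r$, $\ell=s_0$ and $n=\partial_z/c_0$. We use the coordinates of the hyperboloid model,
\[
x_0=c\cosh z,\qquad x_1=s\cos\theta,\qquad x_2=s\sin\theta,\qquad x_3=c\sinh z .
\]
Since $\iota_{\partial_z}\vol=d(\frac12s^2d\theta)$, integrating \eqref{eq:div} for $K=\partial_z$ gives
\begin{equation}\label{eq:hflux}
b_0=Hs_0/c_0 .
\end{equation}

\subsection{Small mean curvature}
The following fact is known \cite{Lo2}; we include a short proof.

\begin{lemma}\label{le:small}
If $|H|<1$, then $b$ is constant.
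\end{lemma}

\begin{proof}
Let $F=x_0+\lambda x_3$, where $H^2(\lambda^2-1)\le(1-H^2)c_0^2$. The ambient Hessian of $F$ is $F$ times the metric, and $|\nabla F|^2=F^2+\lambda^2-1$. Hence
\[
\Delta_\Sigma F\ge2F-2|H|\sqrt{F^2+\lambda^2-1},
\]
and the right side is positive where $F>c_0$. Since $F=c_0$ on $\Gamma$, the maximum principle gives $F\le c_0$ on $\Sigma$. Therefore $0\le\partial_\nu F=s_0a+\lambda b$ on $\partial\Sigma$.

If $H=0$, then $\lambda$ is arbitrary and $b=0$. Otherwise take the two extreme values of $\lambda$, for which $\lambda^2+s_0^2=c_0^2/H^2$. Then $\lambda^2b^2\le s_0^2(1-b^2)$, which by \eqref{eq:hflux} means $|b|\le|b_0|$. As $b_0$ is the mean of $b$, we conclude that $b\equiv b_0$.
\end{proof}

\subsection{Complex fluxes}
For periodic $f$, define the seminorm
\[
\|f\|^2=\sum_{|k|\ge2}\frac{|f_k|^2}{k^2-1},
\]
and put $v=\Var a+\Var b$.

\begin{proposition}\label{pr:hyp}
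If $\Sigma$ is a disk, then $v\le s_0^2\,\|b\|^2$.
\end{proposition}

\begin{proof}
Consider the complex Killing fields
\begin{align*}
K_1&=(x_0\nabla x_1-x_1\nabla x_0)+i\,(x_2\nabla x_3-x_3\nabla x_2),\\
K_2&=(x_0\nabla x_2-x_2\nabla x_0)+i\,(x_3\nabla x_1-x_1\nabla x_3),
\end{align*}
and extend the metric complex bilinearly. Set $\zeta=\theta+iz$, $U^\flat=dr$ and $W^\flat=sc\,(d\theta-i\,dz)$. Then
\[
K_1=\cos\zeta\,U-\sin\zeta\,W,\qquad K_2=\sin\zeta\,U+\cos\zeta\,W .
\]
One checks that
\[
-d\zeta\wedge W^\flat=2i\,\iota_U\vol,\qquad d\zeta\wedge U^\flat+dW^\flat=2i\,\iota_W\vol .
\]
It follows that $dK_j^\flat=2i\,\iota_{K_j}\vol$, so the forms $\omega_j=*K_j^\flat+iHK_j^\flat$ are closed on $\Sigma$. In their product the terms linear in $H$ cancel, leaving
\[
\omega_1\wedge\omega_2=(1-H^2)\,U^\flat\wedge W^\flat=(1-H^2)\,d\big(\tfrac12s^2(d\theta-i\,dz)\big).
\]
Hence $\int_\Sigma\omega_1\wedge\omega_2=\pi(1-H^2)s_0^2$.

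Lemma \ref{le:area} applies with $x=s_0a$ and $y=is_0(Hc_0-s_0b)$. By \eqref{eq:hflux}, $\av y=ib_0$. Write $f=f^{R}+if^{I}$ with $f^R,f^I$ real. These periodic functions satisfy
\[
(f^{R})''+f^{R}=s_0a',\qquad (f^{I})''+f^{I}=s_0(Hc_0-s_0b).
\]
The first equation forces $a_{\pm1}=0$. So by \eqref{eq:wirt},
\[
\calW(f^{R})=s_0^2\sum_{|k|\ge2}\frac{k^2|a_k|^2}{k^2-1}\ge s_0^2\Var a,\qquad \calW(f^{I})=s_0^4\,\|b\|^2 .
\]
Since $\Sigma$ is a disk, $\calP(\omega_1,\omega_2)=0$, and the real part of the identity in Lemma \ref{le:area} reads
\[
(1-H^2)s_0^2=s_0^2(1-b_0^2-\Var b)-b_0^2-\calW(f^{R})+\calW(f^{I}).
\]
But $(1+s_0^2)b_0^2=H^2s_0^2$ by \eqref{eq:hflux}. Therefore
\[
s_0^4\,\|b\|^2=s_0^2\Var b+\calW(f^{R})\ge s_0^2\,v .\qedhere
\]
\end{proof}

Since $\|b\|^2\le\frac13\Var b$, this already suffices when $s_0^2<3$. For larger circles we use that $(a,b)$ is a unit vector.

\begin{lemma}\label{le:unit}
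We have $\|b\|^2\le\frac{17}{12}\,(1-|b_0|)\,v$.
\end{lemma}

\begin{proof}
Replacing $b$ by $-b$ if necessary, assume that $b_0\ge0$. Write $(a,b-1)=p+\delta$, where $p\in\R^2$ is constant and $\av\delta=0$. Then $\av|\delta|^2=v$. Also $|p+\delta|^2=2(1-b)$, so
\[
|p|^2+v=2(1-b_0),\qquad b=\mathrm{const}-p\cdot\delta-\tfrac12|\delta|^2 .
\]
By Parseval's identity, $\|p\cdot\delta\|^2\le\frac13|p|^2v$. Every Fourier coefficient of $|\delta|^2$ has modulus at most $v$, and $\sum_{|k|\ge2}(k^2-1)^{-1}=\frac32$. Hence $\|\frac12|\delta|^2\|^2\le\frac38v^2$. The triangle and Cauchy--Schwarz inequalities now give
\[
\|b\|^2\le v\Big(\sqrt{\tfrac13}\,|p|+\sqrt{\tfrac38}\,\sqrt v\Big)^2\le\tfrac{17}{24}\,v\,(|p|^2+v).\qedhere
\]
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{th:main}]
By Lemmas \ref{le:rot} and \ref{le:small}, we may assume that $|H|\ge1$. Then $|b_0|\ge s_0/c_0$ by \eqref{eq:hflux}, so
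\[
s_0^2(1-|b_0|)\le\frac{s_0^2}{c_0(c_0+s_0)}<\frac12 .
\]
Proposition \ref{pr:hyp} and Lemma \ref{le:unit} yield $v\le\frac{17}{24}v$. Thus $v=0$, so $b$ is constant and $\Sigma$ is a cap by Lemma \ref{le:rot}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AR} U. Abresch and H. Rosenberg, \emph{A Hopf differential for constant mean curvature surfaces in $\sph^2\times\R$ and $\HH^2\times\R$}, Acta Math. 193 (2004), 141--174; \emph{Generalized Hopf differentials}, Mat. Contemp. 28 (2005), 1--28.

\bibitem{ALP} L. J. Al\'\i as, R. L\'opez and B. Palmer, \emph{Stable constant mean curvature surfaces with circular boundary}, Proc. Amer. Math. Soc. 127 (1999), 1195--1200.

\bibitem{Ar} N. Aronszajn, \emph{A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order}, J. Math. Pures Appl. 36 (1957), 235--249.

\bibitem{Br} H. Brezis, \emph{Some of my favorite open problems}, Atti Accad. Naz. Lincei Rend. Lincei Mat. Appl. 34 (2023), 307--335.

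\bibitem{BEMR} F. Brito, R. Sa Earp, W. H. Meeks III and H. Rosenberg, \emph{Structure theorems for constant mean curvature surfaces bounded by a planar curve}, Indiana Univ. Math. J. 40 (1991), 333--343.

\bibitem{dCF} M. do Carmo and I. Fern\'andez, \emph{A Hopf theorem for open surfaces in product spaces}, Forum Math. 21 (2009), 951--963.

\bibitem{CL} M. P. Cavalcante and J. H. de Lira, \emph{Examples and structure of CMC surfaces in some Riemannian and Lorentzian homogeneous spaces}, Michigan Math. J. 55 (2007), 163--181.

\bibitem{Da} B. Daniel, \emph{Isometric immersions into 3-dimensional homogeneous manifolds}, Comment. Math. Helv. 82 (2007), 87--131.

\bibitem{FMMR} L. Ferrer, F. Mart\'\i n, R. Mazzeo and M. Rodr\'\i guez, \emph{Properly embedded minimal annuli in $\HH^2\times\R$}, arXiv:1704.07788.

\bibitem{Ka} N. Kapouleas, \emph{Compact constant mean curvature surfaces in Euclidean three-space}, J. Differential Geom. 33 (1991), 683--715.

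\bibitem{KKS} N. Korevaar, R. Kusner and B. Solomon, \emph{The structure of complete embedded surfaces with constant mean curvature}, J. Differential Geom. 30 (1989), 465--503.

\bibitem{Lo2} R. L\'opez, \emph{Hypersurfaces with constant mean curvature in hyperbolic space}, Hokkaido Math. J. 29 (2000), 229--245.

\bibitem{Lo} R. L\'opez, \emph{Constant mean curvature surfaces with boundary}, Springer Monographs in Mathematics, Springer, 2013.

\bibitem{LM} R. L\'opez and S. Montiel, \emph{Constant mean curvature discs with bounded area}, Proc. Amer. Math. Soc. 123 (1995), 1555--1558.

\bibitem{NSST} B. Nelli, R. Sa Earp, W. Santos and E. Toubiana, \emph{Uniqueness of $H$-surfaces in $\HH^2\times\R$, $|H|\le1/2$, with boundary one or two parallel horizontal circles}, Ann. Global Anal. Geom. 33 (2008), 307--321.

\end{thebibliography}

\end{document}
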